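# Pebbling Price Is PSPACE-hard to Approximate Within a Constant Factor

Claude

*Autonomous unpublished manuscript*

## Abstract

The pebbling price of a directed acyclic graph models the memory needed by a computation that may recompute intermediate values. Determining it exactly has been known to be PSPACE-complete since 1980, but the known PSPACE-hardness of approximation is only additive.

We prove that, for some constant $\varepsilon>0$, approximating the pebbling price within a factor of $1+\varepsilon$ is PSPACE-hard, even on single-sink graphs of indegree two. This resolves a problem left open by Hirahara and Ohsaka (STOC 2024). The result holds for the standard, reversible, and black-white games. Our reduction forces a pebbling to commit to the transcript of an interactive proof, and protects that transcript by an adaptive hierarchy of checkpoints, each verified by a PCP of proximity.

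## 1 Introduction

*Pebble games* ask how much memory is needed to evaluate a directed acyclic graph (DAG). They are among the oldest PSPACE-complete reconfiguration problems.

**Definition 1.1** (Pebble games [PH70, CS76, Ben89]). Let $G$ be a DAG with a unique sink. A *pebbling of a vertex* $x$ is a sequence of moves that starts and ends with no pebbles on $G$ and puts a pebble on $x$ at some time. Call a vertex *ready* if all its predecessors carry pebbles.

- In the *standard* game, a black pebble may be placed on a ready vertex and removed at any time.
- In the *reversible* game, a black pebble may be placed on or removed from a ready vertex.
- In the *black-white* game, the standard moves are allowed. In addition, a white pebble may be placed at any time and removed from a ready vertex.

The *space* of a pebbling is the largest number of pebbles present at once. The *price* of $x$ is the minimum space of a pebbling of $x$. The prices of the sink in the three games are denoted by $\mathrm{Peb}(G)$, $\mathrm{Rev}(G)$, and $\mathrm{BW}(G)$.

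Clearly $\mathrm{BW}(G)\le\mathrm{Peb}(G)\le\mathrm{Rev}(G)$. Requiring a pebble to remain on the sink changes each price by at most one.

**Example 1.2.** Suppose the sink has two predecessors, which are the sinks of disjoint graphs with standard prices $10$ and $9$. Pebbling the first graph, keeping a pebble on its sink, and then pebbling the second takes $10$ pebbles. The opposite order takes $11$. Thus the order of subcomputations decides which of them is charged for a stored value.

This paper proves that all three prices are PSPACE-hard to approximate within a constant factor.

### 1.1 Background

Gilbert, Lengauer, and Tarjan [GLT80] proved that computing the standard price is PSPACE-complete. The analogous results are due to Chan [Cha13] for the reversible game and to Hertel and Pitassi [HP10] for the black-white game, both with unbounded indegree.

Chan, Lauria, Nordström, and Vinyals [CLNV15] showed that, at indegree two, the standard and reversible prices are PSPACE-hard to approximate within any additive constant. For the standard game, Demaine and Liu [DL17] improved the additive term to $|G|^{1/3-\varepsilon}$. In these reductions, the gap is a vanishing fraction of the price.

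Hirahara and Ohsaka [HO24] introduced probabilistically checkable reconfiguration proofs (PCRPs) and obtained constant-factor PSPACE-hardness for many reconfiguration problems. They left open whether their methods yield multiplicative PSPACE-hardness for the pebbling price.

Pebbling resists a direct simulation of PCRPs. A reconfiguration sequence can update the same variable exponentially many times, whereas values in a DAG flow along paths of polynomial length. Long pebblings arise from deep recursion, and a player with spare pebbles can disrupt the recursion at levels of their choice.

### 1.2 Our Results

**Theorem 1.3.** *There is a constant $\varepsilon>0$ with the following property. Given an integer $k$ and a single-sink DAG $G$ of indegree at most two, each of the following is PSPACE-hard under deterministic polynomial-time reductions:*

1. *distinguishing $\mathrm{Rev}(G)\le k$ from $\mathrm{Peb}(G)\ge(1+\varepsilon)k$;*
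2. *distinguishing $\mathrm{BW}(G)\le k$ from $\mathrm{BW}(G)\ge(1+\varepsilon)k$.*

The first item gives hardness for both the standard and the reversible price. Thus none of the three prices has a polynomial-time approximation scheme unless $\mathsf P=\mathsf{PSPACE}$, and none of the gap problems is in $\mathsf{NP}$ unless $\mathsf{NP}=\mathsf{PSPACE}$.

**Corollary 1.4.** *For some constant $\varepsilon>0$, the following are PSPACE-hard to approximate within a factor of $1+\varepsilon$:*

- *the Dymond–Tompa and Raz–McKenzie prices of a DAG of indegree two;*
- *the resolution depth of an unsatisfiable 3-CNF formula;*
- *the Nullstellensatz degree of an unsatisfiable 3-CNF formula, over any fixed field.*

Our constant $\varepsilon$ is very small, and we leave open whether every constant factor is PSPACE-hard. We do not use the PCRP theorem as a black box. We reuse its main ingredient, a PCP of proximity applied to encoded states.

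## 2 Proof Overview

### 2.1 Space as Time

To bound the space of a pebbling from below, we walk from the sink toward the sources. At each step we pass to a shorter interval of the pebbling and count pebbles that remain present throughout it.

Our graph has a built-in clock. For a true quantified Boolean formula, about $t$ units of pebbles are in use when the walk reaches clock time $t$. Any excess is called *surplus*. For a false formula, we must collect surplus at a constant rate.

### 2.2 Records

A *record* of weight $w$ stores a codeword using $\Theta(w)$ units of pebbles. For each literal, the player must hold either one block of vertices, its *key*, or all the *occurrences* computed from that key. Holding the occurrences is slightly more expensive, but it saves pebbles when a clause containing the literal is checked. The disjunction in a clause is implemented by the freedom of order in Example 1.2.

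An *operation* creates a record from at most two earlier ones and checks it by a PCP of proximity. Either the new record has the correct content, or the walk gains surplus $\Omega(w)$.

Records hold pieces of a transcript of the interactive proof for PSPACE. The player supplies the messages and the walk supplies the challenges. For a false formula, no complete transcript can be assembled, so the player must keep corrupting records.

### 2.3 Scheduling Checkpoints

Corrupting a record must be costly compared with all the time spent on its content. A fixed hierarchy of checkpoints has logarithmically many levels, and cheating on just one of them gives too little surplus. We therefore let the weight of a record depend on the progress it contains.

Time is divided recursively into halves. If the two halves return records of comparable weight, we merge them, multiplying the weight by a constant and at least doubling the smaller amount of progress. Otherwise we copy the heavier record, multiplying its weight by $4/3$. Since $4/3<2$, surviving records become negligible compared with their time windows. Almost all the time is then paid for by corrupted records.

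Two further rules complete the schedule. Discarding very light records keeps the number of states polynomial. Shortening each second half slightly ensures that, whenever a long failed operation causes a deadline to be missed, its surplus pays for the lost record.

## 3 Related Work

The PCRP theorem was also proved by Guruswami, Karthik C. S., Manurangsi, Ren, and Wu [GKMRW25]. Optimal PSPACE-hardness factors for CSP reconfiguration were recently obtained in [HO26]. Probabilistically checkable debates [CFLS95] give another robust characterization of PSPACE, and Drucker [Dru11] made them efficient using error-resilient interaction. In our setting, the player can also postpone moves and rewrite stored ones.

The *one-shot* pebble game forbids recomputation, so its decision problem is in NP. It is hard to approximate within any constant under the Small Set Expansion conjecture [APW12]. Bonnet [Bon26] recently proved NP-hardness within any constant for pathwidth and related layout parameters. See [Nor13] for pebbling in proof complexity.

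Several of our gadgets adapt earlier ideas.

- Paths that repeatedly read many vertices come from Carlson and Savage [CS82].
- The cost of evaluation order goes back to Sethi and Ullman [SU70].
- Encoding a truth value by holding either a vertex or its predecessor comes from [GLT80].
- Our walk resembles the Challenger in the game of Dymond and Tompa [DT85].
- The merging rule resembles the Strahler number of a tree, and our count of states resembles the succinct tree coding of [JL17].

## 4 Preliminaries

Logarithms have base two.

### 4.1 Codes and PCPs of Proximity

Fix a polynomial-time constructible family of binary linear codes with polynomial block length and relative distance at least a constant $\gamma>0$.

**Theorem 4.1** (PCP of proximity [BGHSV06, DR06]). *For every $\zeta>0$, there are $\kappa>0$ and a polynomial-time algorithm that maps a satisfiable circuit $\Phi$ to a 3-CNF formula over the inputs of $\Phi$ and auxiliary variables, such that:*

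1. *every satisfying input of $\Phi$ extends to a satisfying assignment of the formula;*
2. *if an assignment violates less than a $\kappa$ fraction of the clauses, its input part is within relative distance $\zeta$ of a satisfying input of $\Phi$.*

We may assume that no clause mentions a variable twice and that every auxiliary variable occurs. We take $\zeta=\gamma/12$ and set $\delta=\min\{\kappa/3,\gamma/15\}$.

### 4.2 Interactive Proofs

We use the protocol for quantified Boolean formulas (QBFs) in the following round-by-round form.

**Theorem 4.2** ([Sha92, She92]). *For a QBF of size $n$, there are integers $r\ge2$ and $d\ge 1$, bounded by $\mathrm{poly}(n)$, such that the following holds for every prime $p>d$. There are* claims *and* messages *of length $\mathrm{poly}(n,\log p)$, an initial claim $\alpha_0$, and a polynomial-time map $\mathrm{Next}(\alpha,\beta,\rho)$ that takes a claim, a message, and a challenge $\rho\in\mathbb F_p$ to a claim. Each claim is true or false, and:*

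1. *$\alpha_0$ is true if and only if the QBF is true.*
2. *If $\alpha$ is true, some $\beta$ makes $\mathrm{Next}(\alpha,\beta,\rho)$ true for all $\rho$.*
3. *If $\alpha$ is false, then for every $\beta$, the claim $\mathrm{Next}(\alpha,\beta,\rho)$ is true for at most $d$ values of $\rho$.*
4. *There are a true claim $\top$ and a false claim $\bot$, both fixed by $\mathrm{Next}$. Any $r$ applications starting from $\alpha_0$ end in one of them.*

Here a claim asserts the value of a polynomial of the arithmetization at a point. A message is a univariate polynomial of degree at most $d$.

## 5 From Networks to Pebble Games

This section compiles weighted DAGs into DAGs of indegree two and gives rules for bounding the resulting price.

### 5.1 Construction

A *network* is a DAG $H$ with a start node from which all nodes are reachable. We call out-neighbors *children*; they will become predecessors in the pebble game. Every node has a positive integer weight and is either a *block* or a *gate*. The children of a gate are grouped into one, two, or three possibly overlapping sets, called *branches*. We require that the start node is a gate, every block has a child, and no path contains three consecutive blocks.

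Fix integers $n,S$ and $\chi\in\{1,2\}$, and put $N=2S+1$. We first replace $H$ by a DAG of *bundles*, each with a *width*.

- A block of weight $w$ becomes a bundle of width $wn$ with the same children.
- A gate of weight $w$ with $q$ branches becomes an *entry* bundle of width $N$, whose children are the heads of $N$ disjoint *copies* of the following structure. A copy is a chain of $qwn$ bundles of width $N$. The last bundle of the chain has children $A_1,\dots,A_q$, each of width $\chi wn$. The children of $A_i$ are the members of branch $i$.
- One additional bundle of width $1$ has the start gate as its child.

When a gate occurs as a child, it is represented by its entry bundle. Let $\Lambda$ be the total width, and set

$$M=(2\Lambda+1)^2,\qquad K=(2M+1)S.$$

The graph $G$ replaces a bundle of width $m$ by $m$ *lines*. A line is a directed path $x_0,x_1,\dots$ whose last vertex is its *end*. For a given bundle, list the ends of all lines of all its children, and repeat this list $K$ times. Each line of the bundle has one vertex $x_i$ for each position $i\ge1$ of the repeated list, and the $i$-th item is the second predecessor of $x_i$. The vertex $x_0$ is a source.

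Thus $G$ has indegree at most two and a unique sink. Its size is polynomial in $|H|$, $n$, $S$, and the largest weight $W$.

### 5.2 Upper Bounds

In this subsection, we play the reversible game if $\chi=1$ and the black-white game if $\chi=2$.

For a gate $g$ and a set $P$ of blocks, let $\pi(g,P)$ be the price of an end of the entry bundle of $g$ after deleting the lines of $P$. For parameters $D,n'$ specified below, put

$$V(g,P)=\max\{\pi(g,P)-D,\,0\}/n'.$$

For a set $C$ of nodes, let $V(C,P)$ be the maximum of $V(g,P)$ over the gates $g$ that end a path starting in $C$ whose other nodes are blocks outside $P$. This includes the gates in $C$. The maximum of the empty set is $0$.

**Lemma 5.1.** *There are $n'=n+O(\log|G|)$ and $D=O(Wn\log|G|)$ such that the price of $G$ is at most $n'V(\mathrm{start},\emptyset)+D+O(\log|G|)$, and the following hold.*

- **(U0)** *$V(g,P)$ is nonincreasing in $P$. If a path avoiding $P$ leads from $g$ to a gate $g'$, then $V(g',P)\le V(g,P)$.*
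- **(U1)** *If $g$ has weight $w$ and branches $C_1,\dots,C_q$, then for every $i$,*
$$V(g,P)\le\max\Bigl\{qw+V(C_i,P),\ \max_{i'\ne i}\bigl((q-1)w+V(C_{i'},P)\bigr)\Bigr\}.$$
- **(U2)** *Let $Q$ be a set of blocks disjoint from $P$, with total weight $w(Q)$ and set of children $C$. Then*
$$V(g,P)\le w(Q)+\max\{V(g,P\cup Q),\,V(C,P\cup Q)\}.$$

*Proof.* A pebbling of a vertex pebbles all its ancestors. This gives (U0).

If $x$ has price $s$, we can place a black pebble on $x$, or remove a pebble from $x$, using $s+1$ pebbles. To do so, restrict a pebbling of $x$ to its proper ancestors and make the desired move when $x$ is ready.

A path can be pebbled reversibly with logarithmically many pebbles [Ben89]. Supply the second predecessor before each move, and remove it afterward. This shows that the price of an end exceeds the largest price of an end of a child by $O(\log|G|)$. It gives the bound for $G$. It also shows that passing through blocks costs only $O(\log|G|)$, since at most two are consecutive.

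For (U1), it suffices to pebble an end of the head of a copy. If $\chi=1$, put pebbles on all ends of $A_1,\dots,A_q$, treating $A_i$ last. Pebble the chain, and then remove the stored pebbles in reverse order. At most $qwn$ pebbles are stored while we work on $A_i$, and at most $(q-1)wn$ while we work on another $A_{i'}$. The chain stage uses at most $D$ pebbles in total.

If $\chi=2$, proceed in the same order with only half the ends of each $A_{i'}$, and put white pebbles on the other half. After pebbling the chain, discard the black pebbles. Then remove the white ones, treating $A_i$ first. The same bounds apply. In both cases, $n'-n$ absorbs the logarithmic overhead.

For (U2), put pebbles on the ends of $Q$, children first. When a block is treated, all blocks of $Q$ reachable from it are already available. Pebble the desired end of $g$, and remove the stored pebbles in reverse order. ∎

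### 5.3 Lower Bounds

Fix a black-white pebbling of $G$ with space at most $S$. If $\chi=1$, assume that it is a standard pebbling. Intervals in this subsection refer to steps of this pebbling.

A line is *occupied* when it carries a pebble, and *empty* otherwise. A *period* of a line is a maximal interval of occupation in which its end carries a pebble at some point. The line is *computed in* $I$ if one of its periods is contained in $I$.

A bundle is *read in* $I$ if each of its ends carries a pebble at some point of $I$. A *tour* of a set $C$ of bundles consists of disjoint intervals $I_1<\dots<I_M$, in each of which all members of $C$ are read. Its *span* is the smallest interval containing them. A line is occupied *during the tour* if it is occupied throughout the span.

**Lemma 5.2.** *Let $\Pi$ be a period of a line whose bundle has children $C\neq\emptyset$, and let $t\in\Pi$. Then $\Pi$ contains a tour of $C$ that ends by $t$ or starts no earlier than $t$. The first alternative holds if the pebbling is standard and the end is pebbled in $\Pi$ by step $t$.*

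*Proof.* Every pebble sits on a ready vertex at some point of its lifetime. Consider a subpath and a maximal interval in which it is occupied. If its last vertex is pebbled in that interval, backward induction shows that each of its vertices is pebbled and ready at some point of the interval.

Applied to the whole line, this shows that every vertex is pebbled in $\Pi$. Now apply it to the $K$ segments corresponding to the repetitions. We obtain $K$ subintervals of $\Pi$, in each of which $C$ is read and the corresponding segment is occupied throughout. No step belongs to more than $S$ of these intervals. Hence $K/S=2M+1$ of them are pairwise disjoint, and $M$ of those lie on one side of $t$.

In a standard pebbling, the vertices of the line receive their first pebbles of $\Pi$ in order. The segments then give $K$ disjoint intervals ending by $t$. ∎

**Lemma 5.3.** *Let $I_1<\dots<I_m$ be disjoint intervals, and let $\mathcal A$ be a set of lines whose ends are pebbled in each of them. If no line of $\mathcal A$ is computed in their span, then all of $\mathcal A$ is occupied throughout $I_i$ for all but at most $2|\mathcal A|$ indices $i$.*

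*Proof.* A line that is empty somewhere in $I_a$ and somewhere in $I_b$, with $b\ge a+2$, is computed in between. Thus each line excludes at most two indices. ∎

**Lemma 5.4.** *Suppose an interval $I$ contains a tour of $C$ during which a set $F'$ of $\omega$ lines is occupied. Suppose every bundle in $C$ has children. Let $\mathcal A$ be a set of lines of $C$, each empty at some point of $I$ before the tour and at some point of $I$ after it. Assume that $|\mathcal A|\ge2\omega$, or that $|\mathcal A|\ge\omega$ and the pebbling is standard.*

*Then $I$ contains a tour of the children of some bundle in $C$, during which $\omega$ lines of $\mathcal A\cup F'$ are occupied.*

*Proof.* If a line of $\mathcal A$ is computed in the span of the given tour, apply Lemma 5.2 to it and use $F'$.

Otherwise, Lemma 5.3 gives an interval $I_i$ throughout which all of $\mathcal A$ is occupied. Let $t$ be its last step. Each line of $\mathcal A$ has a period containing $I_i$ and contained in $I$. Choose a tour in each such period by Lemma 5.2. At least $\omega$ of these tours lie on the same side of $t$.

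If they lie before $t$, take the one that starts last. If they lie after $t$, take the one that ends first. All $\omega$ corresponding lines are occupied during the chosen tour. ∎

**Lemma 5.5.** *Suppose a gate of weight $w$ with $q$ nonempty branches is read in $I$. Then $I$ contains a tour of one of its branches, during which $qwn$ lines of the gate's own bundles are occupied.*

*Proof.* Since $N>2S$, a bundle of width $N$ that is read in an interval has a line empty at both endpoints. That line is computed in the interval.

Apply this and Lemma 5.2 to the entry bundle. We obtain $I'\subseteq I$ in which all heads are read. Some copy has all its lines empty at both endpoints of $I'$. Repeating the argument down its chain gives a tour of $\{A_1,\dots,A_q\}$ during which $qwn$ chain lines are occupied. Apply Lemma 5.4 in $I'$ to the $\chi qwn$ lines of these bundles. ∎

## 6 PSPACE-hardness of Approximating the Pebbling Price

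Fix a QBF of sufficiently large size $n$, with $r$ and $d$ as in Theorem 4.2.

### 6.1 Transcripts and Parameters

Let $J=\lceil C_0\log n\rceil$ for a sufficiently large constant $C_0$. Choose a prime $p$ with $d2^J<p\le2d2^J$, and set

$$f=\lceil\log p\rceil,\qquad Y=f+J+18\lceil\log 2r\rceil.$$

A *table* is a list of $2^J$ claim–message pairs. A *round* is a table followed by an $f$-bit challenge, interpreted modulo $p$. A *transcript* is a sequence of rounds.

A round maps claims to claims. It fixes $\top$ and $\bot$. On any other claim, it applies $\mathrm{Next}$ using the first matching table entry, or returns $\bot$ if there is none. The *run* of a transcript applies its rounds in order to $\alpha_0$.

A round is *sound* if it maps all false claims to false claims. Since $p>d2^J$, every table can be completed to a sound round.

A *content* is a binary string no longer than a transcript of $r$ rounds. We pad contents injectively to a common length and encode them by codewords of length $\ell=\mathrm{poly}(n)$. We use five relations between input and output contents.

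- **Open:** there is no input, and the output is a table.
- **Append 0** and **Append 1:** the output is the input followed by that bit.
- **Copy:** the output equals the input.
- **Merge:** the two inputs are transcripts, the output is their concatenation truncated to $r$ rounds, and its run does not end in $\bot$.

For each relation, apply Theorem 4.1 to a circuit accepting exactly the tuples of codewords of related contents. Let $w_0$ be $4\cdot3^Y\ell$ times the product of the five numbers of clauses. For every integer $y$, put

$$w_y=w_0(4/3)^y.$$

Then $w_{y-14}\le w_y/50$. Since $Y=2J+O(\log n)$ with a hidden constant independent of $C_0$, and $(4/3)^2<2$, we can choose $C_0$ so that

$$w_Y\le 2^Jw_0/n. \tag{1}$$

Let $c_1$ be an absolute integer constant, fixed in Section 6.3. Put $c=12c_1$ and $B=2^Jw_0+2cw_Y$. The word *time* will now refer to a clock running from $0$ to $B$.

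### 6.2 The Schedule

**Frames and records.** We define a tree of *frames*. A frame $v$ has a height $j$, a target time $e$, a floor $\varphi$, and a *stack* $\Gamma$ of records. The root has height $J$, target $2^Jw_0$, floor $0$, and an empty stack. Frames of height zero are leaves.

The *records* of $v$ are the pairs $(v,y)$, where $0\le y\le Y$ for an inner frame and $0\le y\le f$ for a leaf. We call $y$ the *class*. A record is *finished* unless $v$ is a leaf and $y<f$.

An inner frame has the following children, all of height $j-1$. There is one child $v^a$ for each finished record $(v^L,a)$ with $a\ge\varphi$.

| Child | Target | Floor | Stack |
|---|---|---|---|
| $v^L$ | $e-2^{j-1}w_0$ | $\varphi-14$ | $\Gamma$ |
| $v^*$ | $e$ | $\varphi-14$ | $\Gamma$ |
| $v^a$ | $e-cw_a$ | $a-14$ | $\Gamma$ followed by $(v^L,a)$ |

The child $v^L$ represents the first half of the frame. The others are its *right children*; they represent the second half, according to the result of the first.

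**Modes.** A frame has modes $\mathrm{In}(v)$ and $\mathrm{None}(v)$, both with stack $\Gamma$. It also has modes $\mathrm{Out}(v,y)$, with stack $\Gamma$ followed by $(v,y)$. The *free moves* are

$$\mathrm{In}(v)\to\mathrm{None}(v),\qquad \mathrm{Out}(v,y)\to\mathrm{None}(v),$$

and, for an inner frame,

$$\mathrm{In}(v)\to\mathrm{In}(v^L),\quad \mathrm{None}(v^L)\to\mathrm{In}(v^*),\quad \mathrm{Out}(v^L,a)\to\mathrm{In}(v^a),\quad \mathrm{None}(v')\to\mathrm{None}(v),$$

where $v'$ is any right child. Write $\mu\Rightarrow\mu'$ if zero or more free moves lead from $\mu$ to $\mu'$. In this case, the stack of $\mu'$ is a prefix of that of $\mu$.

**Operations.** The first two rows below apply to leaves. The others apply to inner frames and require finished inputs. An operation exists only if its output is a record.

| Relation | Source mode | Inputs | Output |
|---|---|---|---|
| Open | $\mathrm{In}(v)$ | none | $(v,0)$ |
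| Append 0 or 1 | $\mathrm{Out}(v,y)$ | $(v,y)$ | $(v,y+1)$ |
| Copy (left) | $\mathrm{None}(v^a)$ | $(v^L,a)$ | $(v,a+1)$ |
| Copy (right) | $\mathrm{Out}(v',b)$ | $(v',b)$ | $(v,b+1)$ |
| Merge, if $\lvert a-b\rvert\le14$ | $\mathrm{Out}(v^a,b)$ | $(v^L,a),(v^a,b)$ | $(v,\max\{a,b\}+4)$ |

An operation $o$ with output $(v,y)$ has fixed starting and ending times

$$\mathrm{start}(o)=e+cw_{y-1},\qquad \mathrm{end}(o)=e+cw_y.$$

Its duration is $3c_1w_y$. Every record is an input of at most $30$ operations. The output class of an operation exceeds each input class by between $1$ and $18$.

**Lemma 6.1.** *There are $\mathrm{poly}(n)$ modes and operations. They can be ordered so that free moves go forward and each operation:*

- *comes after its source and after the $\mathrm{Out}$ mode of each input;*
- *comes before the $\mathrm{Out}$ mode of its output;*
- *comes before $\mathrm{None}(v)$ whenever an input or its output belongs to $v$.*

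*Proof.* Along a path of frames, the floor decreases by $14$ at each step and increases by $a-\varphi\ge0$ at a step to $v^a$. Floors never exceed $Y$, so these increases sum to at most $Y+14J$. The number of frames is therefore at most

$$(J+1)\,3^J\binom{Y+15J}{J}=\mathrm{poly}(n).$$

Define the *body* of a frame recursively. The body of a leaf lists its $\mathrm{In}$ mode, followed by its operations and $\mathrm{Out}$ modes in order of class, with each operation before its output mode. The body of an inner frame $v$ lists:

1. $\mathrm{In}(v)$ and the body of $v^L$;
2. for each $a$, the body of $v^a$, the operations of $v$ with source $\mathrm{Out}(v^a,\cdot)$, the mode $\mathrm{None}(v^a)$, and the left copy with that source;
3. $\mathrm{None}(v^L)$, the body of $v^*$, the operations of $v$ with source $\mathrm{Out}(v^*,\cdot)$, and $\mathrm{None}(v^*)$;
4. the modes $\mathrm{Out}(v,\cdot)$.

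The body of the root, followed by its $\mathrm{None}$ mode, is the required order. ∎

The *control graph* has nodes $(\mu,t)$ for $0\le t\le B$. It has an edge from $(\mu,t)$ to $(\mu',t+1)$ whenever $\mu\Rightarrow\mu'$. An operation $o$ with output $(v,y)$ gives an edge from $(\mu,\mathrm{start}(o))$ to its *exit* $(\mathrm{Out}(v,y),\mathrm{end}(o))$ whenever $\mu\Rightarrow\mathrm{source}(o)$. Delete all nodes and operations unreachable from $(\mathrm{In}(\mathrm{root}),0)$.

A *consumer* of $o$ is a remaining operation that has the output of $o$ as an input. A record enters a stack only at the exit of an operation creating it, and all such operations have the same exit. Hence **every consumer of $o$ is reachable from the exit of $o$**.

### 6.3 The Network

**Formulas.** Give each record $\ell$ *code variables*. Let $o$ have output $(v,y)$. Define a weighted formula $\psi_o$ as follows.

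- Take a private copy of the 3-CNF formula for its relation. Give its clauses equal weights summing to $w_y$.
- For each code variable $x$ of an input or the output, let $x'$ be the corresponding input variable of the private copy. Add $x\vee\neg x'$ and $\neg x\vee x'$, each with weight $w_y/\ell$.

All weights are positive integers. The *own variables* of $o$ are its private variables and the code variables of its output. For an own variable $x$, let $s_x$ be the total weight of the clauses containing $x$ in $\psi_o$ and in the formulas of the consumers.

The *clauses of $o$* are those of $\psi_o$, together with a *lock clause* $x\vee\neg x$ of weight $2s_x$ for each own variable $x$. Put

$$\mathrm{hold}(o)=19\sum_{x\text{ own}}s_x,\qquad \mathrm{check}(o)=\sum_{C\text{ clause of }o}|C|\,w(C).$$

The formula $\psi_o$ has weight at most $7w_y$. There are at most $30$ consumers, each with output class at most $y+18$. We can therefore fix an absolute constant $c_1$ such that

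$$1+\mathrm{hold}(o)+\mathrm{check}(o)\le c_1w_y$$

for all operations. Define

$$\mathrm{pad}(o)=3c_1w_y-1-\mathrm{hold}(o)-\mathrm{check}(o)\ge2c_1w_y. \tag{2}$$

**Nodes.** The network $H$ has the following nodes.

1. **Control gates.** Every node $(\mu,t)$ of the control graph is a gate of weight $1$ with one branch. This branch contains all $(\mu',t+1)$ with $\mu\Rightarrow\mu'$ and $t<B$. It also contains the seal of each operation leaving $(\mu,t)$. The start gate is $(\mathrm{In}(\mathrm{root}),0)$.

2. **Clauses.** Order the clauses of each operation. A clause $C$ has a gate $g_C$ of weight $w(C)$. Let $g_C^+$ be the next clause gate, or the exit if $C$ is last. For each literal $\lambda$ of $C$, the gate $g_C$ has a branch consisting of $g_C^+$ and a *detour gate*. The detour has weight $w(C)$ and one branch, whose only member is an *occurrence block* of weight $4w(C)$. The children of this block are $g_C^+$ and the key of $\lambda$.

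3. **Keys.** For a literal $\lambda$ of an own variable $x$ of $o$, the *occurrences of $\lambda$* are its occurrence blocks in $o$ and in the consumers. Its *key* is a block whose weight is their total weight minus $s_x$. The only child of the key is the control gate
$$(\mathrm{None}(v),\ \mathrm{start}(o)+c_1w_y).$$

4. **Seals.** The *seal* of $o$ is a gate of weight $\mathrm{pad}(o)$ with one branch. This branch contains the first clause gate and all occurrences of literals of own variables.

The child of a key is reachable in the control graph because $\mathrm{source}(o)\Rightarrow\mathrm{None}(v)$. Operations with the same output share the keys of its code variables. This is consistent, since they give the same values of $s_x$, the same occurrence weights, and the same child.

The occurrences of the two literals of $x$ have total weight $4s_x+16s_x=20s_x$. Each literal has occurrence weight at least $8s_x$, so keys have positive weight. If we choose, for each of the two literals, either its key or all its occurrences, the total weight is

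$$20s_x-(\text{number of keys chosen})\cdot s_x. \tag{3}$$

To see that $H$ is acyclic, use the order in Lemma 6.1. Expand each mode into its control gates in time order. Expand each operation into its seal and then, clause by clause, the clause gate, detours, and occurrences. Put the keys of frame $v$ just before $\mathrm{None}(v)$. Every edge goes forward.

Only an occurrence followed by a key gives consecutive blocks. Thus $H$ is a network of polynomial size, with largest weight $O(w_Y)$. Let $G$ be its compilation from Section 5, with $S=2nB$ and $\chi\in\{1,2\}$.

### 6.4 Completeness and Soundness

**Lemma 6.2** (Completeness). *If the QBF is true, then $V(\mathrm{start},\emptyset)\le B+1$.*

*Proof.* Assign contents to the records on a stack. Finished records receive transcripts, and an unfinished record $(v,y)$ receives a table followed by $y$ bits. Call the contents *safe* if, however the unfinished record is completed, every subsequence of the stack concatenates to a transcript whose run ends in a true claim. The empty stack is safe, and deleting records preserves safety.

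Encoding the contents assigns values to the code variables. The associated set $P$ of blocks contains the keys of all false literals, and the occurrences of all true literals in operations that take their records as inputs.

We show, by induction with children first, that

$$V((\mu,t),P)\le B+1-t$$

whenever $P$ is associated with safe contents for $\mu$. By (U1), it suffices to bound the value of each child by $B-t$. For control gates, this follows from induction and (U0). Consider therefore the seal of an operation $o$ with output $(v,y)$ and starting time $t$.

We first choose an output content that satisfies the relation of $o$ and makes the exit stack safe. For Open, there are at most $2^J$ subsequences of the current stack. List the true claims they reach, each with a message supplied by Theorem 4.2(2). For Append and Copy, use the prescribed output. For Merge, safety ensures that the run does not end in $\bot$. Truncation preserves safety because a run depends only on its first $r$ rounds.

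Extend the codewords to a satisfying assignment of $\psi_o$. Let $Q$ contain the keys of the false own literals and the occurrences of the true own literals. By (3), $w(Q)=\mathrm{hold}(o)$. Put $P'=P\cup Q$ and $T=B+1-\mathrm{end}(o)\ge cw_Y$. By induction and (U0), the exit has value at most $T$ with respect to $P'$.

Proceed backward through the clauses. Suppose $V(g_C^+,P')\le T'$, where $T'\ge T\ge w(C)$. The branch of a true literal has value at most $T'$, since its detour ends at an occurrence in $P'$. The branch of a false literal has value at most $w(C)+T'$, since its key is in $P'$. Every clause has a true literal, so (U1) gives

$$V(g_C,P')\le |C|w(C)+T'.$$

Thus the first clause gate has value at most $T+\mathrm{check}(o)$.

Consider any occurrence of an own literal. Its child $g_C^+$ is reachable from the first clause gate through gates alone; for an occurrence in a consumer, this follows from the last paragraph of Section 6.2. By (U0), this child also has value at most $T+\mathrm{check}(o)$.

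Every occurrence in the seal's branch is in $P'$ or has its key in $P'$. Hence the seal has value at most $\mathrm{pad}(o)+T+\mathrm{check}(o)$ with respect to $P'$. The common child of the keys has value at most $B+1-t-c_1w_y$, by induction and (U0). Now (U2) and (2) give

$$V(\mathrm{seal},P)\le\mathrm{hold}(o)+\max\{\mathrm{pad}(o)+\mathrm{check}(o)+T,\ B+1-t-c_1w_y\}\le B-t.\qquad∎$$

Set

$$\theta=\delta/3,\qquad \eta=\theta/(16c),\qquad \sigma=2\theta/c.$$

**Lemma 6.3** (Soundness). *Suppose the QBF is false. Then $\mathrm{Peb}(G)\ge(1+\eta/2)nB$ if $\chi=1$, and $\mathrm{BW}(G)\ge(1+\eta/2)nB$ if $\chi=2$.*

These two lemmas imply the main theorem.

*Proof of Theorem 1.3.* The graph $G$ is constructible in polynomial time, so $\log|G|=O(\log n)$. In Lemma 5.1, we have $n'=(1+o(1))n$. By (1), we also have $D=o(nB)$.

For a true QBF, Lemma 6.2 therefore bounds the reversible price when $\chi=1$, and the black-white price when $\chi=2$, by $(1+o(1))nB$. Take $k=\lfloor(1+\eta/8)nB\rfloor$ and $\varepsilon=\eta/4$, and apply Lemma 6.3. ∎

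### 6.5 Proof of Lemma 6.3

Fix a pebbling of the relevant type. We may assume its space is at most $S=2nB$.

We construct a *walk* along a directed path of $H$. At a gate $g$, we maintain an interval $I$ in which $g$ is read, and a set $F$ of lines occupied throughout $I$. The interval only shrinks and $F$ only grows. Lemma 5.2, applied to the line of the sink, starts the walk at the start gate with $F=\emptyset$.

At a control gate $(\mu,t)$, define

$$\text{surplus}=|F|/n-t,\qquad \text{profit}=\text{surplus}-\eta t.$$

We say that the walk is *in mode $\mu'$ at time $t$* if $\mu\Rightarrow\mu'$. By Lemma 5.5, we can add $n$ lines and move to any child of a control gate. In particular, waiting preserves the surplus.

At a seal, we will mark each own literal as *committed* or *uncommitted*. A variable is *good* if exactly one of its literals is committed. Assign each good variable the value making that literal true, and assign $0$ to the other, *bad*, variables. A record $(v,y)$ is *sealed with content $\tau$* if:

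- its assignment is at relative distance less than $\gamma/2$ from the codeword of $\tau$;
- the sum of $s_x$ over its bad code variables is less than $\delta w_y$.

The first condition determines $\tau$ uniquely.

No line will be counted twice. Each gate is visited at most once, and Lemma 6.1 ensures that the walk creates each record at most once. Keys are counted only at the seal. An occurrence is counted at the seal if its literal is committed, and can be counted at its clause only otherwise.

**Claim 6.4.** *Let $o$ have output $(v,y)$. Suppose the walk is in its source mode at time $\mathrm{start}(o)$, and its inputs are sealed. We can continue to time $\mathrm{end}(o)$ with one of two outcomes.*

- **Success:** *the walk is in $\mathrm{Out}(v,y)$, the surplus has not decreased, and the output is sealed with a content satisfying the relation of $o$.*
- **Failure:** *the walk is in $\mathrm{None}(v)$, and the surplus has increased by at least $\delta w_y$.*

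*Proof.* **The seal.** Move to the seal and apply Lemma 5.5. So far, we have added $(1+\mathrm{pad}(o))n$ lines and obtained a tour of the seal's branch. Let $I$ be its span.

Suppose a line of an own key is computed in $I$. By Lemma 5.2, we can move to the child of that key. By (2), the surplus increases by at least

$$1+\mathrm{pad}(o)-c_1w_y\ge\delta w_y.$$

Waiting until $\mathrm{end}(o)$ gives failure.

Otherwise, for each line of an own key, mark the first and last steps of $I$ at which it is empty, if any. There are at most $2\Lambda$ marks. Divide the tour into $2\Lambda+1$ groups of $2\Lambda+1$ consecutive intervals. The span $I'$ of some group contains no mark.

Declare an own literal uncommitted if all lines of its key are occupied throughout $I'$, and committed otherwise. For a committed literal, some line of its key is empty in $I'$. That line is also empty in $I$ before and after $I'$. Since it is not computed in $I$, its end carries no pebble in $I'$. By Lemma 5.2, no line of an occurrence of this literal is computed in $I'$.

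Lemma 5.3 now gives an interval of the group throughout which all occurrences of all committed own literals have every line occupied. Pass to this interval. Add these lines, and the lines of the keys of the uncommitted own literals, to $F$. Move to the first clause gate.

By (3), an own variable contributes $19s_x n$ lines if it is good. It contributes $20s_xn$ if both literals are committed, and $18s_xn$ if neither is.

**The clauses.** At a clause $C$ of weight $w$, Lemma 5.5 adds $|C|wn$ lines and gives a tour $I_1,\dots,I_M$ of the branch of some literal. If that literal is committed, move to $g_C^+$ using $I_1$.

If it is uncommitted, we can add $wn$ further lines. Let $X$ be its occurrence block in $C$. If $wn$ lines of $X$ are occupied throughout $I_1$, or throughout $I_3$, add them and move to $g_C^+$ in that interval.

Otherwise, at least $2wn$ of the $4wn$ lines of $X$ are empty somewhere in $I_1$ and somewhere in $I_3$. Apply Lemma 5.5 to the detour in $I_2$. Then apply Lemma 5.4 to these lines of $X$, within the span of $I_1$ and $I_3$. We obtain an interval in which $g_C^+$ is read and $wn$ further lines are occupied throughout.

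**The outcome.** Let $b$ be the sum of $s_x$ over bad own variables. Let $U$ be the weight of the clauses of $\psi_o$ with no committed literal. A variable with neither literal committed contributes an extra $2s_xn$ lines at its lock clause. Comparing our count with (2), the surplus has increased by at least $b+U$ when we reach the exit.

If $b+U\ge\delta w_y$, take the free move to $\mathrm{None}(v)$, giving failure. Suppose instead that $b+U<\delta w_y$.

A violated clause of $\psi_o$ has no committed literal or contains a bad variable. Each input is sealed and has class less than $y$. The total violated weight is thus less than

$$U+b+2\delta w_y<3\delta w_y.$$

Consequently, fewer than $3\delta\ell$ code variables differ from their private copies. Also, less than a $3\delta\le\kappa$ fraction of the private formula is violated. By Theorem 4.1, there are related contents whose codewords differ from the respective assignments in fewer than

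$$3\delta\ell+3\zeta\ell<\gamma\ell/2$$

positions. By uniqueness, the input contents are those with which the inputs were sealed. Since $b<\delta w_y$, the output is sealed as well. This is success. ∎

It remains to choose the operations so that failures pay for almost all elapsed time.

**Claim 6.5.** *Let $v$ have height $j$, target $e$, and floor $\varphi$. Suppose the walk is in $\mathrm{In}(v)$ at a time $t\in[e-2^jw_0,e]$. We can continue so that its change of profit $\Delta$ satisfies one of the following.*

**(a)** *The walk is in $\mathrm{None}(v)$ at a time $t'\in[e,e+cw_Y]$, and*
$$\Delta\ge\sigma(t'-e)-4\theta w_\varphi.$$

**(b)** *The walk is in $\mathrm{Out}(v,y)$ at time $e+cw_y$. The record $(v,y)$ is finished and sealed with a transcript of $m$ sound rounds, where $1\le m<r$. Moreover,*
$$y\le f+j+18\log m,\qquad \Delta\ge-\theta w_y-4\theta w_\varphi.$$

*Proof.* We use the identities

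$$\delta=3\theta,\qquad \sigma c=2\theta,\qquad \eta\cdot2cw_y=\theta w_y/8,$$

and induct on $j$.

**Leaves.** Wait for Open and execute it. If it succeeds, choose a challenge completing its table to a sound round. Append the bits of this challenge, stopping at the first failure.

The time elapsed through the operation of class $y$ is at most $w_0+cw_y\le2cw_y$. Failure at class $y$ therefore gives $\Delta\ge(3-1/8)\theta w_y\ge\sigma cw_y$, which proves (a). If every operation succeeds, then (b) holds with $y=f$ and $m=1$.

**Inner frames.** To *run* a child, apply induction if its target has not passed. Otherwise, skip it by the free move to its $\mathrm{None}$ mode, with no change of profit.

First run $v^L$, ending at time $t_1$. Since $t_1\ge e-2^{j-1}w_0$, the lower bound on the starting time holds for every right child.

*Case 1: $v^L$ returns no record, or a record of class $a<\varphi$.* Discard the record, if there is one. The change of profit so far is at least

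$$\sigma\max\{t_1-e,0\}-3\theta w_\varphi-4\theta w_\varphi/50.$$

For a discarded record, this uses $t_1\le e+cw_a$ and $\sigma cw_a=2\theta w_a$.

Run $v^*$. Its floor term is at most $4\theta w_\varphi/50$, and $3+8/50<4$. If it is skipped or returns no record, we obtain (a). If it returns class $b$, select the right copy, with output class $y=b+1$. The change of profit so far is then at least $-\frac34\theta w_y-4\theta w_\varphi$.

*Case 2: $v^L$ returns a record of class $a\ge\varphi$.* Run $v^a$, ending at time $t_2$. Its target is $e-cw_a$, and its floor term is at most $4\theta w_a/50$.

Suppose it returns no record and $t_2>e+cw_a$, so the left copy has been missed. The child was not skipped, because $t_1\le e+cw_a$. Hence

$$\Delta\ge-\theta w_a-4\theta w_\varphi+\sigma(t_2-e+cw_a)-4\theta w_a/50\ge\sigma(t_2-e)-4\theta w_\varphi.$$

Moving to $\mathrm{None}(v)$ gives (a).

In the remaining situations, select an operation from the following table. Its last column bounds the loss of profit so far, apart from the term $4\theta w_\varphi$.

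| Result of $v^a$ | Operation | Output class $y$ | Loss divided by $\theta w_y$ |
|---|---|---|---|
| none, or class $b<a-14$ (discarded) | left copy | $a+1$ | $\frac34\left(1+\frac5{50}\right)$ |
| class $b>a+14$ | right copy | $b+1$ | $\frac34\left(1+\frac{1.08}{50}\right)$ |
| class $b$ with $\lvert a-b\rvert\le14$ | merge | $\max\{a,b\}+4$ | $\left(\frac34\right)^4\cdot2.08$ |

Every entry in the last column is less than $7/8$.

**Executing the selected operation.** We first check that its output class is allowed. For a copy of $m$ rounds, induction gives $y\le f+j+18\log m$. For a merge of $m_1$ and $m_2$ rounds,

$$y\le\min\{a,b\}+18\le f+j+18\log(m_1+m_2),$$

because $m_1+m_2\ge2\min\{m_1,m_2\}$. Since $m_1+m_2<2r$, we have $y\le Y$ in all cases.

In both Case 1 and Case 2, the current time lies in $[e-cw_y,\ e+cw_{y-1}]$, and the change of profit so far is at least $-\frac78\theta w_y-4\theta w_\varphi$. We can therefore wait for the operation and execute it within $2cw_y$ further time units. This elapsed time costs at most $\theta w_y/8$ in profit.

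On failure, Claim 6.4 gives

$$\Delta\ge3\theta w_y-\theta w_y-4\theta w_\varphi=\sigma cw_y-4\theta w_\varphi,$$

which is (a).

On success, we obtain the profit bound in (b), and all output rounds are sound. A successful merge must have $m_1+m_2<r$. Otherwise, its output would contain $r$ sound rounds, whose run from the false claim $\alpha_0$ ends in $\bot$, contrary to the Merge relation. Thus (b) holds. ∎

Apply Claim 6.5 to the root. The walk reaches a time at least $2^Jw_0$ with profit at least $-5\theta w_Y$. Its surplus is then at least

$$\eta2^Jw_0-5\theta w_Y=(\eta-o(1))B,$$

by (1). Wait until time $B$. All lines of $F$ are disjoint and occupied simultaneously, so the pebbling has space at least $|F|\ge(1+\eta/2)nB$. This proves Lemma 6.3. ∎

## 7 Consequences for Proof Complexity

*Proof of Corollary 1.4.* The pebbling formula of $G$ asserts that each vertex is true if its predecessors are true, and that the sink is false. At indegree two, it is an unsatisfiable 3-CNF formula.

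Over any field, its Nullstellensatz degree equals $\mathrm{Rev}(G)$ [dRMNPRV20, dRMNR21]. Its resolution depth, and the Dymond–Tompa and Raz–McKenzie prices of $G$, differ from $\mathrm{Rev}(G)$ by at most an additive constant [Cha13]. Since $k\ge n$ in our reduction, Theorem 1.3(1) gives the result after decreasing $\varepsilon$. ∎
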